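\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\vf}{\varphi}
\newcommand{\ve}{\varepsilon}
\newcommand{\dd}{\mathsf d}
\newcommand{\Fix}{\operatorname{Fix}}

\begin{document}

\title[Maximal Entropy for Dispersing and Defocusing Billiards]{On the Measure of Maximal Entropy for Dispersing and Defocusing Billiard Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

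\begin{abstract}
We study the collision map $T$ of a planar billiard with dispersing, flat, and focusing walls which satisfies Wojtkowski's defocusing condition. Corners, cusps, and neutral periodic orbits are allowed. We prove that $T$ always has a measure of maximal entropy $h_*$. If the Liouville measure is ergodic, then this measure is unique and has full support. If the Liouville measure is mixing, then the measure of maximal entropy is Bernoulli, the number of hyperbolic points of period $n$ lies between two constant multiples of $e^{nh_*}$, and these points equidistribute. One argument thus covers Sinai billiards, dispersing tables with corners or cusps, stadia, Bunimovich flowers, and the cardioid. It needs no uniform hyperbolicity, no complexity bound, and no control of the recurrence to singularities. The main step is to show that all ergodic measures of positive entropy lie in a single homoclinic class.
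\end{abstract}

\maketitle

\section{Introduction}

\subsection{Measures of Maximal Entropy for Chaotic Billiards}

In the 1970s, Bowen \cite{Bo1,Bo2} proved that a mixing Anosov diffeomorphism $T$ has exactly one measure of maximal entropy. This measure is Bernoulli and describes the distribution of periodic orbits. Moreover, if $h$ is the topological entropy, then
\begin{equation}\label{eq:bowen}
C^{-1}e^{nh}\le \#\Fix T^n\le Ce^{nh}\qquad\text{for all large }n\,.
\end{equation}
Buzzi, Crovisier, and Sarig \cite{BCS} extended uniqueness to transitive $C^\infty$ surface diffeomorphisms of positive entropy. They showed that a homoclinic class carries at most one measure of maximal entropy, and that only one class matters.

Billiards are the basic hyperbolic systems with singularities. They become chaotic through two mechanisms: dispersion, discovered by Sinai \cite{Si}, and defocusing, discovered by Bunimovich \cite{Bun}. Wojtkowski \cite{Wo} found a geometric condition which includes both and which also produces new tables, such as the cardioid. The Liouville measure of these billiards is well understood \cite{CM}. Much less is known about their measures of maximal entropy.

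Baladi and Demers \cite{BD} obtained the first result. For finite horizon Sinai billiards satisfying a sparse recurrence condition, they used a transfer operator to construct a unique measure of maximal entropy, and they showed that it is Bernoulli. Carrand \cite{Ca} gave a direct proof of existence. Climenhaga and Day \cite{CD} proved existence, uniqueness, and mixing without sparse recurrence. They leave the Bernoulli property open, and they name nonuniformly hyperbolic billiards as a goal. A recent preprint \cite{St} is devoted to the stadium.

The counting arguments of \cite{BD,CD} play uniform expansion against a linear bound on the complexity of the singularities. Uniform expansion is lost in the presence of flat walls, focusing walls, or cusps, and the complexity bound is unavailable in the presence of corners. Symbolic dynamics \cite{LM,LOP} does not need uniformity, but it only sees \emph{adapted} measures, those for which the logarithm of the distance to the singularities is integrable. Nonadapted measures of positive entropy exist \cite{CDLZ}, so a proof of uniqueness must deal with them.

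\subsection{Summary of Main Results}

We consider tables with $C^2$ walls which satisfy Wojtkowski's condition and which are neither polygons nor discs (Definition~\ref{def:table}). Following \cite{BD}, we let $h_*$ be the growth rate of the number of domains of continuity of $T^n$.

Our first result (Theorem~\ref{thm:exist}) is that $h_*$ is the maximum of the entropies of the invariant measures. Our main result (Theorem~\ref{thm:unique}) is the following principle:
\begin{quote}
\emph{If the Liouville measure is ergodic, the measure of maximal entropy is unique. If the Liouville measure is mixing, the measure of maximal entropy is Bernoulli.}
\end{quote}
In the second case we also obtain both bounds in \eqref{eq:bowen} for hyperbolic periodic points, together with their equidistribution (Theorem~\ref{thm:periodic}). Mixing of the Liouville measure is known for the classical examples (Section~\ref{sec:examples}), so the results apply to them without further assumptions.

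\subsection{Gates --- Organisation of the Paper}

We replace hyperbolic estimates by monotonicity and plane topology. Our basic object is a \emph{gate}, a finite configuration which forces unstable and stable cylinders to cross. Orbit segments running from gate to gate can be concatenated freely.

The results are stated in Section~\ref{sec:statements}. In Section~\ref{sec:mono} we show that cylinders are connected and convex for a partial order. In Section~\ref{sec:exist} we use the nonplanarity of the graph $K_{3,3}$ to show that the singularities carry no entropy. This replaces the complexity bound and gives existence. In Section~\ref{sec:gates} we attach a gate to every ergodic measure of positive entropy, adapted or not. Section~\ref{sec:class} contains the key step: all these gates communicate. Indeed, the stable leaves of such a measure have infinite total length, while the points with an unstable leaf shorter than $\ve$ have Liouville measure $O(\ve)$, so the former cannot stop all Liouville-typical unstable leaves. Section~\ref{sec:mme} deduces the main theorems by counting words.

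Several ideas are borrowed. The strategy through homoclinic classes comes from \cite{BCS}, and the use of plane geometry in place of uniform hyperbolicity is in the spirit of Buzzi's work on piecewise affine homeomorphisms \cite{Bu}. Connectedness of cylinders was proved for Sinai billiards in \cite[Lemma~3.1]{BD}. The cones and the quadratic form are Wojtkowski's \cite{Wo,LW}. The sum over returns in Proposition~\ref{prop:short} is taken from the tail bound of Sinai and Chernov \cite{SC,LW}. The decomposition of words in Section~\ref{sec:growth} follows the pattern of Climenhaga and Thompson \cite{CT}.

\begin{remark}[What Is Not Proved]
We do not remove the assumption that the Liouville measure is ergodic. We obtain no rate of mixing, and we do not decide whether the measure of maximal entropy is adapted, a question raised in \cite{BD,CD}. Hyperbolic tables which violate \eqref{eq:W} below are not covered.
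\end{remark}

\section{Full Statement of Main Results}\label{sec:statements}

\subsection{Wojtkowski Tables and the Entropy $h_*$}

A \emph{table} $Q$ is the compact closure of a connected open subset of the plane or of a flat two-torus, bounded by finitely many \emph{walls}. A wall is an embedded compact $C^1$ arc, of class $C^2$ away from its endpoints, with $Q$ on one side only. Walls meet only at their endpoints, which we call \emph{corners} whatever the angle. (Smooth closed curves are cut into several walls.) On the interior of each wall, the curvature $\kappa$ is either positive (\emph{dispersing}), zero (\emph{flat}), or negative (\emph{focusing}). We assume that segments in the interior of $Q$ have length at most some $\tau_{\max}<\infty$, which is automatic in the plane.

A \emph{chord} is a segment with endpoints on $\partial Q$ and otherwise contained in the interior of $Q$. If an endpoint is interior to a focusing wall, and the chord makes the angle $\vf$ with the normal there, we put $\dd=\cos\vf/|\kappa|$. At any other endpoint we put $\dd=0$. A chord is \emph{circular} if it joins interior points of focusing walls lying on one circle. It is \emph{neutral} if it is circular or joins two flat walls.

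The phase space $M$ is a disjoint union of open rectangles, one for each wall, with coordinates $(r,\vf)$. Here $r$ is arclength and $\vf\in(-\pi/2,\pi/2)$ is the outgoing angle. Let $D\subset M$ be the open set of points whose ray first meets $\partial Q$ transversally and away from the corners, and let $\cS=M\setminus D$. The collision map $T\colon D\to M$ is a $C^1$ diffeomorphism onto its image. It preserves the Liouville probability measure $m$, which is proportional to $\cos\vf\,dr\,d\vf$. The connected components of $D$ are called \emph{cells}. The chords of a cell are either all neutral or all non-neutral. In the second case the cell is \emph{strict}.

\begin{definition}\label{def:table}
We call $Q$ a \emph{Wojtkowski table} if it has finitely many cells, at least one of them is strict, and the length $\tau$ of every non-circular chord satisfies
\begin{equation}\label{eq:W}
\tau>\dd+\dd'\,,
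\end{equation}
where $\dd$ and $\dd'$ refer to its two endpoints. (Circular chords have $\tau=2\dd=2\dd'$.)
\end{definition}

Let $M'$ be the set of points at which all positive and negative iterates of $T$ are defined. By an invariant measure we mean a $T$-invariant Borel probability measure on $M'$. Let $\cM_n$ be the set of connected components of the domain of $T^n$, and put
\[
h_*=\lim_{n\to\infty}\frac1n\log\#\cM_n\,.
\]
The limit exists and is finite by Lemma~\ref{lem:cyl}.

\begin{theorem}[Variational Principle and Existence]\label{thm:exist}
For every Wojtkowski table, $h_*>0$ and $h_*=\max\{h_\mu(T):\mu\text{ invariant}\}$.
\end{theorem}

\subsection{The Measure $\mu_*$ and Periodic Orbits}

A measure is \emph{totally ergodic} if it is ergodic for $T^k$ for all $k\ge1$. Mixing measures are totally ergodic.

\begin{theorem}[Uniqueness and Bernoulli Property]\label{thm:unique}
Let $Q$ be a Wojtkowski table such that $m$ is ergodic. Then $T$ has a unique measure of maximal entropy $\mu_*$, which gives positive mass to every nonempty open set. There is $C<\infty$ such that
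\[
e^{nh_*}\le\#\cM_n\le Ce^{nh_*}\,,\qquad\forall n\ge1\,.
\]
If $m$ is totally ergodic, then $\mu_*$ is Bernoulli.
\end{theorem}

Neutral periodic orbits come in continuous families, so we leave them out. Let $\Fix_n$ be the set of $z\in M'$ with $T^nz=z$ whose orbit visits a strict cell. These are the hyperbolic periodic points.

\begin{theorem}[Counting Periodic Orbits]\label{thm:periodic}
Let $Q$ be a Wojtkowski table such that $m$ is totally ergodic. There is $C<\infty$ such that
\[
C^{-1}e^{nh_*}\le\#\Fix_n\le Ce^{nh_*}\qquad\text{for all large }n\,.
\]
The uniform probability measures on $\Fix_n$ converge weakly to $\mu_*$.
\end{theorem}

\subsection{On the Hypotheses}\label{sec:examples}

Finiteness of the number of cells is automatic for algebraic walls, and it is standard for dispersing tables. Condition \eqref{eq:W} holds in the following three cases.
\begin{enumerate}
\item There are no focusing walls. This includes finite horizon Sinai billiards, dispersing tables with corners and cusps, and polygons with convex scatterers.
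\item Every focusing wall is a circular arc whose full disc lies in $Q$, as for stadia and Bunimovich flowers. Then $\tau\ge\max(2\dd,2\dd')$. Equality in \eqref{eq:W} would make the two circles tangent at two points, hence equal.
\item The table is the cardioid, whose radius of curvature is a strictly concave function of arclength \cite{Wo}.
\end{enumerate}
For ergodicity and mixing of $m$, under the usual smoothness and nondegeneracy assumptions, see \cite{Si,CM} for Sinai billiards, \cite{Re} for corners and cusps, \cite{Bun,CM} for stadia and flowers, \cite{Sz,Ma} for the cardioid, and \cite{DM} for general results. For Sinai billiards, $\mu_*$ is the measure of \cite{BD,CD}.

\section{Monotonicity of the Billiard Map}\label{sec:mono}

From now on $Q$ is a Wojtkowski table. Put $\varsigma=-1$ on focusing walls and $\varsigma=1$ on the others. We use the coordinates $(r,y)$ with $y=\varsigma\vf$. If primes refer to the image point, the standard formula for the derivative \cite[(2.26)]{CM} becomes
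\[
DT=\frac{-\varsigma}{\cos\vf'}\,A\,,\qquad
A=\begin{pmatrix}
\varsigma(\tau\kappa+\cos\vf)&\tau\\
\varsigma\varsigma'(\tau\kappa\kappa'+\kappa\cos\vf'+\kappa'\cos\vf)&\varsigma'(\tau\kappa'+\cos\vf')
\end{pmatrix},
\]
with $|\det A|=\cos\vf\cos\vf'$. If the first wall is focusing, then $A_{11}=|\kappa|(\tau-\dd)$. In that case $A_{21}$ equals $\kappa\kappa'(\tau-\dd-\dd')$ if the second wall is focusing, and $|\kappa|\kappa'(\tau-\dd)+|\kappa|\cos\vf'$ if it is not. The other cases are symmetric or obvious. By \eqref{eq:W},
\begin{equation}\label{eq:pos}
A_{11},A_{12},A_{22}>0\,,\qquad A_{21}\ge0\,,\qquad A_{21}>0\text{ on strict cells.}
\end{equation}

Two points $z,z'$ of the same rectangle are \emph{u-related} if $(r-r')(y-y')\ge0$, and \emph{s-related} if $(r-r')(y-y')\le0$. We add ``strictly'' if the product is nonzero. A curve is \emph{increasing} if its points are pairwise u-related, and \emph{decreasing} if they are pairwise s-related. A \emph{box} is a rectangle with sides parallel to the axes, and $[z,z']$ denotes the closed box, possibly degenerate, with opposite corners $z$ and $z'$. A subset of a rectangle of $M$ is \emph{u-convex} if it contains $[z,z']$ whenever it contains the u-related points $z$ and $z'$. We define \emph{s-convex} sets in the same way.

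The involution $(r,y)\mapsto(r,-y)$ conjugates $T$ to $T^{-1}$. So every statement below has a \emph{mirror version}, in which past and future, and the letters u and s, are exchanged.

\subsection{The Shape of Cylinders}

\begin{lemma}\label{lem:cell}
Every cell $P$ is u-convex, and $TP$ is s-convex.
\end{lemma}

\begin{proof}
We first show that every $z\in\cS$ is a limit of other points of $\cS$ lying in the closed south-east quadrant at $z$. The same argument applies to the north-west quadrant.

Let $b$ be the point where the ray of $z$ first meets $\partial Q$. The rays aimed at $b$ form a curve through $z$ which is tangent to $\{A_{11}dr+A_{12}dy=0\}$, where $\tau$ is the distance to $b$. By \eqref{eq:W}, its slope at $z$ is negative and finite. If $b$ is not a corner, then the ray is tangent at $b$ to a dispersing wall. The nearby tangent rays belong to $\cS$ and form a curve with the same slope, so we are done.

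Now let $b$ be a corner, and suppose that $N\setminus\{z\}\subset D$ for a small closed box $N$ with north-west corner $z$. All rays of $N\setminus\{z\}$ end on the same wall. By \eqref{eq:pos}, the endpoints of the rays interior to $N$ lie between the endpoints of the rays at the south-west and north-east corners of $N$. So they stay away from the ends of that wall. However, the rays of $N$ aimed at $b$ have endpoints tending to $b$ as they approach $z$. This contradiction proves the claim.

Next, let $z_-,z_+\in P$ be u-related, and suppose that $[z_-,z_+]$ contains a point $z\in\cS$. Join $z_-$ to $z_+$ by a path $\alpha$ in $P$. Choose a compact box $R\subset M$ containing $\alpha$ in its interior, and $0<\delta<d(\alpha,\cS)$. Starting at $z$, move south-east inside $\cS$ by steps shorter than $\delta$, each of length at least half the supremum of the available lengths. This walk leaves $R$. Otherwise it would converge monotonically to a point of $\cS$, and the claim applied at that point would bound the steps from below. Do the same towards the north-west. We obtain a decreasing polygonal line through $z$ which crosses $R$ and avoids $\alpha$. It separates $z_-$ from $z_+$ in $R$, which is absurd. So $[z_-,z_+]\subset D$, and therefore $[z_-,z_+]\subset P$. The statement on $TP$ is the mirror version.
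\end{proof}

By \eqref{eq:pos}, if $z,z'\in P$ are u-related, then so are $Tz,Tz'$, and $T[z,z']\subset[Tz,Tz']$. Together with the mirror version, this gives
\begin{equation}\label{eq:convex}
V\text{ u-convex}\ \Rightarrow\ P\cap T^{-1}V\text{ u-convex},\qquad
U\text{ s-convex}\ \Rightarrow\ T(P\cap U)\text{ s-convex}.
\end{equation}

Label the cells $P_a$ by the letters $a$ of a finite alphabet. For a word $w=w_0\cdots w_{n-1}$ of length $|w|=n$, define the \emph{cylinders}
\[
C(w)=\{z:T^jz\in P_{w_j},\ 0\le j<n\}\,,\quad C^-(w)=T^nC(w)\,,\quad C(u,v)=C^-(u)\cap C(v)\,.
\]
Let $\cL_n$ be the set of words of length $n$ with $C(w)\ne\emptyset$, and $\cL=\bigcup_n\cL_n$.

\begin{lemma}\label{lem:cyl}
Let $U$ be s-convex and $V$ be u-convex, both open and connected.
\begin{itemize}
\item[a)] Any two points $z,z'\in U$ are joined by a path in $U\cap[z,z']$. The same holds for $V$.
\item[b)] The set $U\cap V$ is connected.
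\item[c)] All cylinders are connected, $C(w)$ is u-convex, and $C^-(w)$ is s-convex. In particular, $\#\cM_n=\#\cL_n$ is submultiplicative, and $\#\cL_n\ge e^{nh_*}$.
\end{itemize}
\end{lemma}

\begin{proof}
a) We may assume that $z,z'$ are u-related. The nearest point projection onto $[z,z']$ maps $U$ into $U$. Indeed, it sends $\zeta\in U$ to $\zeta$, to $z$, to $z'$, or to a point of the box spanned by $\zeta$ and one of $z,z'$ to which $\zeta$ is s-related. Now project a path in $U$ from $z$ to $z'$.

b) If $z,z'\in U\cap V$ are u-related, then $[z,z']\subset V$ and we apply a) to $U$. Otherwise $[z,z']\subset U$ and we apply a) to $V$.

c) Use \eqref{eq:convex}, part b), and induction, writing $C(aw)=T^{-1}(TP_a\cap C(w))$.
\end{proof}

\subsection{Backward Contraction}

For a \emph{u-vector} $\xi=(dr,dy)$, that is, one with $dr\,dy\ge0$, put
\[
J(\xi)=\cos\vf\,|dr|\,,\qquad\omega(\xi)=\bigl|dy+|\kappa|\,dr\bigr|\,,\qquad\|\xi\|_*=J(\xi)+\omega(\xi)\,.
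\]
The first two quantities are the width and the angular spread of the outgoing beam. On compact subsets of $M$, the quantity $\|\xi\|_*$ is comparable to the Euclidean norm $|\xi|$. It defines the \emph{$*$-length} of increasing curves.

\begin{lemma}\label{lem:contract}
Let $\xi$ be a u-vector at a point $z$ where $T^n$ is defined.
\begin{itemize}
\item[a)] We have $\|\xi\|_*\le(1+\tau_{\max})\|DT^n\xi\|_*$.
\item[b)] For every compact subset $N$ of a strict cell there are $C$ and $\Lambda>1$ with the following property. If $T^nz\in N$, and $T^jz\in N$ for at least $k$ times $j\in[0,n]$, then $\|\xi\|_*\le C\Lambda^{-k}|DT^n\xi|$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $\xi_j=DT^j\xi$. The formula for $DT$ gives $|dy'-|\kappa'|dr'|=|dy+|\kappa|dr|$, so $\omega(\xi_j)$ is nondecreasing. If the $j$th wall is not focusing, then $A_{11}\ge\cos\vf$ and $J(\xi_j)\le J(\xi_{j+1})$. If it is focusing, then $J(\xi_j)=\dd|\kappa||dr|\le\tau_{\max}\,\omega(\xi_j)$. Hence $J(\xi)\le\max\{J(\xi_n),\tau_{\max}\,\omega(\xi_n)\}$, which proves a).

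For b), let $\mathsf Q=\cos\vf\,dr\,dy$. By \eqref{eq:pos},
\[
\mathsf Q(\xi_{j+1})\ge\frac{A_{11}A_{22}+A_{12}A_{21}}{|A_{11}A_{22}-A_{12}A_{21}|}\,\mathsf Q(\xi_j)\,.
\]
The factor is at least $1$, and it is at least some $\Lambda^2>1$ on $N$. By a) we may assume $k\ge2$. Let $t$ be the time of the first visit to $N$. The entries of $A$ are bounded below on $N$, so $|\xi_t|^2\le C\mathsf Q(\xi_{t+1})\le C\Lambda^{-2(k-2)}|\xi_n|^2$. Finally, $\|\xi\|_*\le C|\xi_t|$ by a).
\end{proof}

\begin{lemma}\label{lem:nbhd}
For $\delta>0$, the points joined to $\cS$ by an increasing $C^1$ curve of $*$-length at most $\delta$ lie in a Borel set $\Sigma_\delta$ with $m(\Sigma_\delta)\le C\delta$. In particular, $m(M')=1$.
\end{lemma}

\begin{proof}
On the torus, we lift each wall to the plane; only finitely many lifts of walls lie within distance $\tau_{\max}$ of it. Describe the line of an outgoing ray by its direction $\theta$ and its signed distance $\rho$ to the origin. The map $z\mapsto(\theta,\rho)$ has Jacobian $\cos\vf$. It has bounded multiplicity, since a wall is a finite union of convex arcs. Along u-vectors, $|d\theta|+|d\rho|\le C\|\xi\|_*$. The line of a point of $\cS$ passes through a corner or is tangent to a dispersing wall. Such lines form finitely many Lipschitz graphs $\rho=\rho(\theta)$, whose $C\delta$-neighbourhood has area $O(\delta)$.
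\end{proof}

\section{Proof of Theorem~\ref{thm:exist} (Existence)}\label{sec:exist}

Let $X$ be the set of bi-infinite sequences all of whose subwords lie in $\cL$, with the shift $\sigma$. The \emph{past} of $x\in X$ is $x^-=x_{(-\infty,0)}$ and its \emph{future} is $x^+=x_{[0,\infty)}$. The itinerary map $M'\to X$ sends an invariant measure $\mu$ to a $\sigma$-invariant measure $\hat\mu$. Invariant measures on $X$ have entropy at most $h_*$. Averaging the uniform distributions on $\cL_n$, as in \cite[proof of Theorem~8.6]{Wa}, gives one of entropy $h_*$. We must show that it comes from $M'$.

\subsection{Coding Preserves Entropy}

\begin{lemma}\label{lem:entropy}
Every invariant measure $\mu$ satisfies $h_\mu(T)=h_{\hat\mu}(\sigma)$. Moreover, $h_m(T)>0$.
\end{lemma}

\begin{proof}
Cut each rectangle into $L\times L$ equal boxes. For the first claim it is enough to show that, for fixed $L$, the points of a cylinder $C(w)$ of length $n$ have polynomially many itineraries through this grid.

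At each time, change the sign of both coordinates and exchange them as needed, in a way depending only on $w$, so that all derivatives have nonnegative entries and positive determinant. Let $z,z'\in C(w)$, and let $t\le n$ be the first time at which their iterates are u-related ($t=n$ if there is none). By Lemma~\ref{lem:cell}, the difference $T^jz-T^jz'$ stays in one closed quadrant for $j<t$, and in one closed quadrant for $j\ge t$.

Let $I_j(z)\in\{1,\dots,L\}$ be the column index of $T^jz$. Then $\Delta_j=I_j(z)-I_j(z')$ does not change sign on $[0,t)$, nor on $[t,n)$. If both $\sum\Delta_j$ and $\sum(j-t+\frac12)\Delta_j$ vanish, it follows that $\Delta=0$. So $(I_j)$ is determined by the two integers $\sum I_j$ and $\sum jI_j$. The same holds for the row indices, and the first claim follows.

For the second claim, let $N$ be a compact box with nonempty interior in a strict cell, and refine the partition into cells by $\{N,M\setminus N\}$. Consider an atom of its $n$th dynamical refinement which visits $N$ at times $0=t_1<\dots<t_k$. It lies in a set $C(w)\cap\bigcap_iT^{-t_i}N$, which is u-convex by \eqref{eq:convex}. This set meets each line of slope $1$ in a segment, whose image under $T^{t_k}$ is an increasing curve in $N$. By Lemma~\ref{lem:contract}b), the atom has measure at most $C\Lambda^{-k}$. By the ergodic theorem, $k\ge cn$ on a subset of $N$ whose measure is bounded below. Hence $h_m(T)>0$.
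\end{proof}

\subsection{The Singularities Carry No Entropy}

Call a pair of nonempty words $(u,v)$ \emph{exposed} if $C(u,v)$ is nonempty and not relatively compact in the cell $P_{v_0}$.

\begin{lemma}\label{lem:k33}
There is $C$ such that, for all $k,l$ and all sets $\mathcal U\subset\cL_k$ and $\mathcal V\subset\cL_l$ with at most $L$ elements each, $\mathcal U\times\mathcal V$ contains at most $CL^{5/3}$ exposed pairs.
\end{lemma}

\begin{proof}
We may assume that all words of $\mathcal V$ begin with the same letter, with cell $P$. By the K\H{o}v\'ari--S\'os--Tur\'an theorem \cite{KST}, a bipartite graph with $L$ vertices on each side and no $K_{3,3}$ has $O(L^{5/3})$ edges. So suppose that $(u_i,v_j)$ is exposed for all $i,j\in\{1,2,3\}$, the $u_i$ being distinct and the $v_j$ being distinct.

The open sets $U_i=C^-(u_i)\cap P$ are disjoint and connected, and so are the sets $V_j=C(v_j)$. Choose points $a_i\in U_i$, $b_j\in V_j$, and $z_{ij}\in U_i\cap V_j$. Choose polygonal paths $\alpha_{ij}\subset U_i$ from $a_i$ to $z_{ij}$ and $\beta_{ij}\subset V_j$ from $b_j$ to $z_{ij}$, all in general position. The edges $e_{ij}=\alpha_{ij}+\beta_{ij}$ form a drawing of $K_{3,3}$. In any such drawing, the total number of crossings between nonadjacent edges is odd \cite{vK}. Writing a dot for intersection numbers modulo $2$, this says that
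\[
\sum_{i\ne i',\,j\ne j'}\alpha_{ij}\cdot\beta_{i'j'}=1\,.
\]
Let $\gamma_{ij}=\sum_{i'\ne i,\,j'\ne j}e_{i'j'}$, which is a closed curve, and let $\operatorname{ind}$ denote the winding number modulo $2$. Then
\[
\operatorname{ind}(\gamma_{ij},z_{ij})=\operatorname{ind}(\gamma_{ij},a_i)+\sum_{i'\ne i,\,j'\ne j}\alpha_{ij}\cdot\beta_{i'j'}\,.
\]
Since $\sum_j\gamma_{ij}=0$ modulo $2$, summing gives $\sum_{i,j}\operatorname{ind}(\gamma_{ij},z_{ij})=1$. So some $\gamma_{ij}$ surrounds $z_{ij}$. The set $U_i\cap V_j$ is connected and avoids $\gamma_{ij}$, so it is surrounded too. A surrounded point lies on a horizontal segment with both ends on $\gamma_{ij}$. By Lemma~\ref{lem:cell}, the union of these segments is a compact subset of $P$. Thus $(u_i,v_j)$ is not exposed, a contradiction.
\end{proof}

\subsection{Stable and Unstable Leaves}

For $x\in X$, taking closures in the closed rectangles, define the compact connected sets
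\[
W^u(x)=\bigcap_n\overline{C^-(x_{[-n,0)})}\,,\qquad W^s(x)=\bigcap_n\overline{C(x_{[0,n)})}\,.
\]
If $W^u(x)$ contains two strictly s-related points, then the interior of their box lies in every $C^-(x_{[-n,0)})$. Distinct pasts give disjoint open boxes, so this happens for only countably many pasts. For every other past, $W^u(x)$ is an increasing arc or a point, and we call the past \emph{thin}. Similarly, all but countably many futures are thin, meaning that $W^s(x)$ is a decreasing arc or a point. We say that a point \emph{has future} $x^+$ if it lies in every $C(x_{[0,n)})$.

\begin{proposition}\label{prop:typical}
Let $\nu$ be an ergodic measure on $X$ with positive entropy. Then $\nu$ gives positive mass to the letter of some strict cell, and $\nu$-almost every $x$ has the following properties.
\begin{itemize}
\item[a)] The cylinders $C(x_{[-n,0)},x_{[0,n)})$ shrink to a point $\pi(x)\in M'$, which is the only point with itinerary $x$.
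\item[b)] The past and the future of $x$ are thin. The measure $\pi_*\nu(\,\cdot\mid x^-)$ charges both sides of $\pi(x)$ in $W^u(x)$, and $\pi_*\nu(\,\cdot\mid x^+)$ charges both sides in $W^s(x)$.
\item[c)] If both endpoints of a subarc of $W^s(x)$ have future $x^+$, then so do all its points, and the subarc is strictly decreasing.
\end{itemize}
\end{proposition}

\begin{proof}
Let $h>0$ be the entropy of $\nu$, and let $0<\eta<h/12$. We use the Shannon--McMillan--Breiman theorem. Outside a set of measure $o(1)$, the words $x_{[-n,0)}$ and $x_{[0,n)}$ take at most $e^{n(h+\eta)}$ values each, and the word $x_{[-n,n)}$ has measure at most $e^{-2n(h-\eta)}$. By Lemma~\ref{lem:k33}, the probability that $(x_{[-n,0)},x_{[0,n)})$ is exposed tends to zero. Applying this to all shifts of $x$, we find that almost surely each cylinder in a) contains the closure of a later one. So the set $Z(x)$ of points with itinerary $x$ is nonempty, compact, and connected.

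By the ergodic theorem, $-\frac1n\log\nu(x_{[0,n)}\mid x^-)\to h$. Hence the conditional measures given the past have no atoms, and the same holds given the future. In particular, the laws of $x^\pm$ have no atoms, so all shifts of $x$ almost surely have thin past and thin future. For a fixed thin past, the sets $Z(x)$ are disjoint subarcs of one arc, and only countably many of them are nondegenerate. This proves a). The measures in b) have no atoms and live on arcs, which gives b).

For c), let $z,z'$ be the endpoints. The subarc of $W^s(\sigma^nx)$ between $T^nz$ and $T^nz'$ lies in $[T^nz,T^nz']$, which is contained in the open set $C^-(x_{[0,n)})$. Its preimage is a connected subset of $W^s(x)\cap C(x_{[0,n)})$ containing $z$ and $z'$. It therefore contains the given subarc. This proves the first part of c).

Suppose that no strict letter is charged. Then typical orbits hit only one circle, or only flat walls. The first case is impossible, because the billiard in a disc has zero entropy. In the second case, unfolding shows that typical points with the same future have parallel rays, and so do typical points with the same past. By b), the first part of c), and its mirror version, $Z(x)$ then contains a horizontal segment around $\pi(x)$. This contradicts a).

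So $x^+$ almost surely contains a strict letter. By \eqref{eq:pos}, two distinct u-related points with future $x^+$ would become strictly u-related after that letter. This contradicts thinness and completes c).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exist}]
Lemma~\ref{lem:entropy} gives $h_\mu(T)\le h_*$ for all $\mu$, and $h_*\ge h_m(T)>0$. If $\nu$ is an ergodic measure on $X$ of entropy $h_*$, then $\pi_*\nu$ is an invariant measure on $M'$ of entropy $h_*$.
\end{proof}

From now on, we identify ergodic measures of positive entropy on $M'$ and on $X$.

\section{Gates}\label{sec:gates}

\subsection{Gates and Passages}

\begin{definition}\label{def:gate}
A \emph{gate} $\Gamma=(p,q,F_\pm,G_\pm)$ consists of two nonempty words $p,q$ and four open sets. Each of $F_\pm$ is a cylinder $C(f)$ or a box with rational corners, and each of $G_\pm$ is a cylinder $C^-(g)$ or a box with rational corners. We require that $U\cap V\ne\emptyset$ whenever
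\begin{itemize}
\item $U\subset C^-(p)$ is open, connected, s-convex, and meets both $F_-$ and $F_+$;
\item $V\subset C(q)$ is open, connected, u-convex, and meets both $G_-$ and $G_+$.
\end{itemize}
A \emph{passage} from $\Gamma$ to a gate $\Gamma'=(p',q',F'_\pm,G'_\pm)$ is a word $w$ which begins with $q$, ends with $p'$, and satisfies
\[
G_i\cap C(w)\cap T^{-|w|}F'_j\ne\emptyset\qquad\text{for all }i,j\in\{-,+\}\,.
\]
A passage from $\Gamma$ to itself is a \emph{loop}.
\end{definition}

There are only countably many gates.

\begin{lemma}\label{lem:concat}
If $w$ is a passage from $\Gamma$ to $\Gamma'$, and $w'$ is one from $\Gamma'$ to $\Gamma''$, then $ww'$ is a passage from $\Gamma$ to $\Gamma''$. A gate has at most $e^{nh_*}$ loops of length $n$.
\end{lemma}

\begin{proof}
By \eqref{eq:convex} and Lemma~\ref{lem:cyl}, the sets $U=T^{|w|}(G_i\cap C(w))$ and $V=C(w')\cap T^{-|w'|}F''_j$ satisfy the conditions in the definition of $\Gamma'$. So they meet, which is the first claim. If there are $L$ loops of length $n$, it follows that $L^k\le\#\cL_{kn}$ for all $k$.
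\end{proof}

\begin{lemma}[Crossings Are Stable]\label{lem:cross}
Let $x$ have a thin past and $x'$ a thin future. Let $\gamma^u\subset W^u(x)$ and $\gamma^s\subset W^s(x')$ be compact subarcs, with $\gamma^s$ strictly decreasing, which share a point interior to both. Then there is $\delta>0$ such that the following holds for every long enough suffix $p$ of $x^-$ and every long enough prefix $q$ of $x'^+$. If $U\subset C^-(p)$ is s-convex and comes within $\delta$ of both ends of $\gamma^u$, if $V\subset C(q)$ is u-convex and comes within $\delta$ of both ends of $\gamma^s$, and if both are open and connected, then $U\cap V\ne\emptyset$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:cyl}a), two points of $U$ near the ends of $\gamma^u$ are joined by a path in $U$ inside the box they span. The intersection of $W^u(x)$ with the box spanned by the ends of $\gamma^u$ is $\gamma^u$. By compactness, the path therefore lies in any prescribed neighbourhood of $\gamma^u$ once $\delta$ is small and $p$ is long. The same holds for $V$ and $\gamma^s$.

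At the common point, the two halves of $\gamma^u$ lie in the closed north-east and south-west quadrants, and those of $\gamma^s$ lie in the two other open quadrants. So the arcs have intersection number $1$ modulo $2$, and the ends of each avoid the other. Choose contractible neighbourhoods of the two arcs so small that the ends of each arc are at positive distance from the neighbourhood of the other. By homotopy invariance, the two paths have intersection number $1$, so they meet.
\end{proof}

\subsection{Gates Occupied by a Measure}

For a gate $\Gamma$, let $A(\Gamma)$ be the set of $x\in X$ such that $x^-$ ends with $p$ and every $C^-(x_{[-n,0)})$ meets both $F_\pm$. Let $B(\Gamma)$ be the set of $x$ such that $x^+$ begins with $q$ and every $C(x_{[0,n)})$ meets both $G_\pm$.

Suppose that $F_\pm=C(f_\pm)$ and $G_\pm=C^-(g_\pm)$, where the four words have the same length $l$. For an ergodic measure $\nu$, let $O_\nu(\Gamma)$ be the set of $x\in A(\Gamma)\cap B(\Gamma)$ such that, for both signs,
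\[
\nu\bigl(x_{[0,l)}=f_\pm\mid x^-\bigr)>0\qquad\text{and}\qquad\nu\bigl(x_{[-l,0)}=g_\pm\mid x^+\bigr)>0\,.
\]
We say that $\nu$ \emph{occupies} $\Gamma$ if $\Gamma$ has this form, $q$ contains a strict letter, and $\nu(O_\nu(\Gamma))>0$.

\begin{lemma}\label{lem:occupy}
Let $\nu$ be ergodic with positive entropy. Then almost every $x$ belongs to $O_\nu(\Gamma)$ for some gate $\Gamma$ occupied by $\nu$.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:typical}b), we can choose two sequences with past $x^-$ whose points lie on opposite sides of $\pi(x)$. We take them in the support of $\nu(\,\cdot\mid x^-)$ and satisfying Proposition~\ref{prop:typical}a). Choose two sequences with future $x^+$ in the same way. By Proposition~\ref{prop:typical}c), Lemma~\ref{lem:cross} applies to the two arcs which they bound.

Let $p=x_{[-l,0)}$ and $q=x_{[0,l)}$. Let $f_\pm$ be the first $l$ letters of the futures of the first two sequences, and $g_\pm$ the last $l$ letters of the pasts of the other two. For large $l$, the cylinders $C(p,f_\pm)$ and $C(g_\pm,q)$ lie within $\delta$ of the ends of the arcs, and $q$ contains a strict letter. So we have a gate with $x\in O_\nu(\Gamma)$. Since there are countably many gates, those with $\nu(O_\nu(\Gamma))=0$ account for a null set of $x$.
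\end{proof}

\begin{lemma}[Typical Orbits Are Passages]\label{lem:passage}
Let the ergodic measure $\nu$ occupy $\Gamma'$, let $\Gamma$ be a gate, and let $\eta>0$. There are $n_0$ and subsets $E\subset B(\Gamma)$ and $E'\subset O_\nu(\Gamma')$, each omitting measure less than $\eta$, such that $x_{[0,n)}$ is a passage from $\Gamma$ to $\Gamma'$ whenever $x\in E$, $\sigma^nx\in E'$, and $n\ge n_0$.

In particular, there is a passage from $\Gamma$ to $\Gamma'$ if $\nu(B(\Gamma))>0$, and one from $\Gamma'$ to $\Gamma$ if $\nu(A(\Gamma))>0$.
\end{lemma}

\begin{proof}
For small $c>0$, let $E'$ be the part of $O_\nu(\Gamma')$ where the conditional probabilities of both words $f'_\pm$ exceed $c$. Let $\cF_n$ be generated by the letters $x_j$ with $j<n$. By martingale convergence, $\nu(B(\Gamma)\mid\cF_n)\to1$ almost everywhere on $B(\Gamma)$. For large $n_0\ge|q|+|p'|$, let $E$ be the part of $B(\Gamma)$ where this probability exceeds $1-c$ for all $n\ge n_0$.

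Let $x\in E$ and $\sigma^nx\in E'$, outside a null set which we remove. Given $\cF_n$, the word $f'_j$ occurs at time $n$ with probability greater than $c$. So the future of some element of $B(\Gamma)$ begins with $x_{[0,n)}f'_j$. Hence $C(x_{[0,n)}f'_j)$ meets both $G_\pm$, as required. The last sentence follows from ergodicity and from the mirror version.
\end{proof}

We call $E$ a \emph{base} for $(\nu,\Gamma)$ if $\nu(E)>0$ and, for some $n_0$, the word $x_{[0,n)}$ is a loop at $\Gamma$ whenever $x,\sigma^nx\in E$ and $n\ge n_0$. Taking $\Gamma=\Gamma'$ in the lemma shows that every subset of $O_\nu(\Gamma)$ of positive measure contains a base.

\section{Short Unstable Leaves --- A Single Homoclinic Class}\label{sec:class}

For $z\in M'$, let $W^u(z)$ be the unstable leaf of its itinerary. We say that $z$ is \emph{$\ve$-long} if $W^u(z)$ contains points at distance $\ve$ from $z$ in both the north-east and the south-west closed quadrants. The next estimate does not use ergodicity.

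\begin{proposition}\label{prop:short}
Let $N$ be an open box with compact closure in a strict cell. There is $C_N$ such that, for all small $\ve$, the points of $N$ which are not $\ve$-long have Liouville measure at most $C_N\ve$.
\end{proposition}

\begin{proof}
Let $N^+$ be a compact neighbourhood of $\overline N$ in the same cell. Take $z\in N\cap M'$ with itinerary $x$, and $n\ge1$. Follow each of the two half-lines of slope $1$ from $T^{-n}z$ until it leaves $C(x_{[-n,0)})$. The images of these half-open segments under $T^n$ are increasing curves in $C^-(x_{[-n,0)})$ which leave $z$ in opposite directions. If both reach distance $\ve$ from $z$ for infinitely many $n$, then $z$ is $\ve$-long. Let $Z_n$ be the set of $z$ for which one of them, say $\gamma$, does not reach distance $\ve$. By Fatou's lemma, it suffices to prove $m(Z_n)\le C\ve+o(1)$ as $n\to\infty$.

The curve $\gamma$ has length at most $2\ve$. By Lemma~\ref{lem:contract}a), each $T^{-j}\gamma$ with $j\le n$ has $*$-length $O(\ve)$. So, for small $\ve$, it lies in $N^+$ whenever $T^{-j}z\in N$. Let $k_j(z)$ be the number of times $t\in[0,j]$ with $T^{-t}z\in N$. By Lemma~\ref{lem:contract}b),
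\begin{equation}\label{eq:length}
T^{-j}\gamma\ \text{ has $*$-length at most }\ \delta_{k_j(z)}\,,\qquad\text{where }\delta_k=C\Lambda^{-k}\ve\,.
\end{equation}

There are two possible reasons why the segment $T^{-n}\gamma$ ends. The first is that it reaches the boundary of its rectangle. If $T^{-n}z$ lies in a given compact set $K\subset M$, then \eqref{eq:length} bounds $k_n(z)$ in terms of $K$. By Poincar\'e recurrence, $k_n\to\infty$ almost everywhere on $N$. So this case has measure at most $m(M\setminus K)+o(1)$ for every $K$, that is, measure $o(1)$.

The second reason is that an iterate of the endpoint lies in $\cS$. Then $T^{-j}z\in\Sigma_{\delta_k}$ for some $j$, where $k=k_j(z)$. So $z$ is the $k$th visit to $N$ of the forward orbit of a point of $\Sigma_{\delta_k}$. The $k$th visit map is piecewise an iterate of $T$, so it does not increase the measure of sets. By Lemma~\ref{lem:nbhd}, this case has measure at most $\sum_km(\Sigma_{\delta_k})\le C\ve$.
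\end{proof}

\begin{theorem}[Single Homoclinic Class]\label{thm:class}
Assume that $m$ is ergodic. Let $\Gamma_1$ and $\Gamma_2$ be gates, each occupied by some ergodic measure of positive entropy. Then there is a passage from $\Gamma_1$ to $\Gamma_2$ which contains any prescribed word of $\cL$. If $m$ is totally ergodic, there are passages from $\Gamma_1$ to $\Gamma_2$ of every sufficiently large length.
\end{theorem}

\begin{proof}
By Lemmas~\ref{lem:entropy} and~\ref{lem:occupy}, $m$ occupies a gate $\Gamma_0$. Let $\nu$ be ergodic with positive entropy, and let it occupy $\Gamma$. We construct a passage from $\Gamma_0$ to $\Gamma$. By Lemmas~\ref{lem:passage} and~\ref{lem:concat}, it is enough to find a gate $\Gamma'$ with
\begin{equation}\label{eq:link}
m(A(\Gamma'))>0\qquad\text{and}\qquad\nu(B(\Gamma'))>0\,.
\end{equation}
Since there are countably many gates, an $m$-typical sequence lies in no $m$-null set $A(\Gamma')$, and a $\nu$-typical sequence lies in no $\nu$-null set $B(\Gamma')$. So it is enough to find an $m$-typical $x$ and a $\nu$-typical $x'$ satisfying the hypotheses of Lemma~\ref{lem:cross}. Small rational boxes around the ends of the two arcs then define a gate with $x\in A(\Gamma')$ and $x'\in B(\Gamma')$.

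By Proposition~\ref{prop:typical}, $\nu$ charges an open box $N$ with compact closure in a strict cell. By parts b) and c) of that proposition, there is $\rho>0$ with the following property. For a set of typical $x'$ of positive measure, $W^s(x')$ has a compact subarc in $N$, of horizontal extent $\rho$, whose points all have future $x'^+$. The law of the future has no atoms. So for any $L$ we can choose $L$ such arcs $\beta_1,\dots,\beta_L$ with distinct futures, and these arcs are disjoint.

On $N$, the entries of $DT$ have a common sign and are bounded away from $0$ and $\infty$. Since $T\beta_i$ is decreasing, there is $K\ge1$, depending only on $N$, such that $\beta_i$ is the graph of a function $y=\beta_i(r)$ with difference quotients in $[-K,-1/K]$.

Consider the points at vertical distance less than $\ve$ from the middle third of some $\beta_i$. For small $\ve$, they form a subset of $N$ of Liouville measure at least $c_NL\rho\ve$, where $c_N>0$ depends only on $N$. Fix $L>2KC_N/(c_N\rho)$, and then take $\ve$ small. By Proposition~\ref{prop:short}, this subset contains an $m$-typical point $z$ which is $2K\ve$-long. Along $W^u(z)$, the function $y-\beta_i(r)$ is monotone, and it changes by at least $2\ve$ over distance $2K\ve$. Hence it takes both signs on the subarc extending to distance $2K\ve$ on each side of $z$. This subarc and $\beta_i$ share a point interior to both, which proves \eqref{eq:link}.

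The mirror version gives a passage from $\Gamma$ to $\Gamma_0$. We can therefore go from $\Gamma_1$ to $\Gamma_2$ through $\Gamma_0$, inserting any loop at $\Gamma_0$. Take a base for $(m,\Gamma_0)$. Every word of $\cL$ has positive $m$-measure, so by ergodicity it occurs in some loop at $\Gamma_0$. If $m$ is totally ergodic, the return times to the base which exceed $n_0$ meet every arithmetic progression. The lengths of the loops at $\Gamma_0$ then form a semigroup with greatest common divisor $1$, which contains all large integers.
\end{proof}

\section{The Measure $\mu_*$}\label{sec:mme}

\noindent\emph{In this section $m$ is ergodic, and we write $h=h_*$.}

\subsection{Uniqueness --- Full Support}

For a base $E$, let $\cG^E_n$ be the set of words $x_{[0,n)}$ with $x,\sigma^nx\in E$, and put $Z_E(n)=e^{-nh}\#\cG^E_n$. By Lemma~\ref{lem:concat}, $Z_E(n)\le1$ for $n\ge n_0$.

\begin{lemma}\label{lem:many}
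Let $E$ be a base for an ergodic measure $\nu$ of entropy $h$. There are $J\ge1$ and $c>0$ such that, for every $n\ge n_0$, we have $Z_E(jn)\ge c$ for some $1\le j\le J$.
\end{lemma}

\begin{proof}
Equip $E$ with the probability $\nu(\,\cdot\mid E)$. Let $R$ be the first return time to $E$ under $\sigma^n$, and let $W=x_{[0,Rn)}$. By Kac's formula, $\mathbb ER\le1/\nu(E)$. So the Shannon entropy $H(R)$ is at most a constant $C$ independent of $n$.

Every ergodic component of $\nu$ for $\sigma^n$ has entropy $nh$. By Abramov's formula, the first return map has entropy $nh\,\mathbb ER$. The partition by the values of $W$ generates for this map. Therefore
\[
nh\,\mathbb ER\le H(W)\le H(R)+\mathbb E\log\#\cG^E_{Rn}\,.
\]
So the nonnegative variable $-\log Z_E(Rn)$ has mean at most $C$. By Markov's inequality, with positive probability it is at most $3C$ while $R\le3/\nu(E)$.
\end{proof}

\begin{lemma}\label{lem:switch}
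For $i=1,2$, let $E_i$ be a base for $(\nu_i,\Gamma_i)$, where $\nu_i$ is ergodic with entropy $h$. Let $u$ be a passage from $\Gamma_1$ to $\Gamma_2$, and let $k\ge1$. Then the map $(w_1,w_2)\mapsto w_1uw_2$, defined for words $w_i\in\cG^{E_i}_{n_i}$ with $k\mid n_i$ and $n_i\ge n_0$, has fibres of unbounded cardinality.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:many}, the sum of $Z_{E_i}(n)$ over the multiples $n$ of $k$ in $[n_0,L]$ is at least $c'L$ for large $L$. So the sum of $e^{-h|w_1uw_2|}$ over the pairs with $n_1,n_2\le L$ is at least $c''L^2$. By Theorem~\ref{thm:class}, there is a passage $u'$ from $\Gamma_2$ to $\Gamma_1$, and each $w_1uw_2u'$ is a loop. If the fibres were bounded, Lemma~\ref{lem:concat} would make the same sum $O(L)$.
\end{proof}

\begin{proposition}\label{prop:unique}
There is a unique measure of maximal entropy $\mu_*$, and it has full support. If $m$ is totally ergodic, so is $\mu_*$.
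\end{proposition}

\begin{proof}
Let $k=1$, or let $k$ be arbitrary if $m$ is totally ergodic. Let $\nu_1,\nu_2$ be ergodic measures of entropy $h$, possibly equal, and let $\nu_i'=\nu_i(\,\cdot\mid Y_i)$ be an ergodic component of $\nu_i$ for $\sigma^k$. We show that $\nu_1'=\nu_2'$. This gives both uniqueness and total ergodicity.

If they differ, there is a function $\psi$ of finitely many letters $x_{[0,l)}$ with $\int\psi\,d\nu_1'>0>\int\psi\,d\nu_2'$. For a word $v$, let $\Psi(v)$ be the sum of $\psi$ over the subwords $v_{[jk,jk+l)}$. By Lemmas~\ref{lem:occupy} and~\ref{lem:passage}, there are occupied gates $\Gamma_i$ and bases $E_i\subset Y_i$. By the ergodic theorem, we may shrink the bases so that, for some $n_1$ and all multiples $n\ge n_1$ of $k$,
\[
\Psi(x_{[-n,0)})>0\ \text{ for }x\in E_1\,,\qquad\Psi(x_{[0,n)})<0\ \text{ for }x\in E_2\,.
\]
Theorem~\ref{thm:class} gives a passage $u$ from $\Gamma_1$ to $\Gamma_2$ whose length is divisible by $k$. Suppose that $w_1uw_2=w_1'uw_2'$ with $|w_1'|\ge|w_1u|+n_1$. Then the overlap of $w_1'$ and $w_2$ is a suffix of the former and a prefix of the latter, so $\Psi$ is both positive and negative on it. Thus the fibres in Lemma~\ref{lem:switch} are bounded, a contradiction.

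Next, suppose that a word $v\in\cL$ has $\mu_*$-measure zero. Take a base $E_1=E_2$ for $\mu_*$ consisting of sequences which avoid $v$, and a loop $u$ containing $v$. The first occurrence of $v$ in $w_1uw_2$ determines $|w_1|$ up to a bounded error, which again contradicts Lemma~\ref{lem:switch}. So $\mu_*$ charges all nonempty cylinders. Every nonempty open set contains one, by Proposition~\ref{prop:typical}a) applied to $m$.
\end{proof}

\subsection{Exact Exponential Growth --- Bernoulli Property}\label{sec:growth}

Fix a gate $\Gamma$ occupied by $\mu_*$, with words $p,q,f_\pm,g_\pm$, the last four of length $l$. We say that $\cE\subset\cL_n$ \emph{branches} if there is a word $u$ ending with $p$ such that $uf_-$ and $uf_+$ are both prefixes of words of $\cE$.

\begin{lemma}[Entropy Gap]\label{lem:gap}
There are $h'<h$ and $C$ such that every $\cE\subset\cL_n$ which does not branch has at most $Ce^{nh'}$ elements.
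\end{lemma}

\begin{proof}
Otherwise there are such sets $\cE_n$, along a sequence of $n$, with $\frac1n\log\#\cE_n\to h$. Fix $k\ge|p|$. Choose $w\in\cE_n$ and $j\in[k,n-l]$ uniformly and independently, and put
\[
Y=w_{[j,j+l)}\,,\qquad U=w_{[0,j)}\,,\qquad U_k=w_{[j-k,j)}\,.
\]
By the chain rule, $H(Y\mid U)\to lh$. Along a subsequence, the law of $w$ seen from position $j$ converges to an invariant measure $\nu$ on $X$, which does not depend on $k$. Since $H(Y\mid U_k)\ge H(Y\mid U)$ for every $k$, the measure $\nu$ has entropy $h$. So $\nu=\mu_*$, and
\begin{equation}\label{eq:info}
\lim_{k\to\infty}\lim_{n\to\infty}\bigl(H(Y\mid U_k)-H(Y\mid U)\bigr)=0\,.
\end{equation}

On the other hand, $\mu_*$ occupies $\Gamma$. By martingale convergence, there is $c>0$ such that, for all large $k$ and then all large $n$, the following event has probability at least $c$: the word $U_k$ ends with $p$, and $\mathbb P(Y=f_\pm\mid U_k)\ge c$ for both signs. Since $\cE_n$ does not branch, one of the probabilities $\mathbb P(Y=f_\pm\mid U)$ vanishes on this event. By Pinsker's inequality, the difference in \eqref{eq:info} is at least $2c^3$, a contradiction.
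\end{proof}

\begin{proposition}\label{prop:growth}
There is $C$ such that $\#\cL_n\le Ce^{nh}$ for all $n$.
\end{proposition}

\begin{proof}
Let $\cB$ be the set of words $v$ beginning with $q$ such that $g_-v$ and $g_+v$ both lie in $\cL$, and let $\cB_n=\cB\cap\cL_n$. A word $u$ which begins with $q$ and ends with $p$ is a loop at $\Gamma$ exactly when $uf_-$ and $uf_+$ both lie in $\cB$.

Write $v\in\cB_n$ as $uv'$, where $u$ is the longest prefix which is a loop, or $u=q$ if there is none. For fixed $u$, the set of the corresponding words $v'$ does not branch, since branching would produce a longer loop. By Lemmas~\ref{lem:concat} and~\ref{lem:gap},
\[
\#\cB_n\le Ce^{nh'}+C\sum_{j\le n}e^{jh}e^{(n-j)h'}\le C'e^{nh}\,.
\]
Now write $w\in\cL_n$ as $w'v$, where $v$ is the longest suffix in $\cB$, or is empty if there is none. For fixed $v$, there is no word $u$ beginning with $q$ such that $g_-u$ and $g_+u$ are both suffixes of corresponding words $w'$. Indeed, $uv$ would then be a longer suffix in $\cB$. The mirror version of Lemma~\ref{lem:gap} gives $\#\cL_n\le Ce^{nh'}+C\sum_{j\le n}e^{(n-j)h'}\#\cB_j\le C''e^{nh}$.
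\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:unique}]
By Lemma~\ref{lem:cyl} and Propositions~\ref{prop:unique} and~\ref{prop:growth}, only the Bernoulli property remains. The entropy $H_n$ of the law of $x_{[0,n)}$ under $\mu_*$ satisfies $nh\le H_n\le nh+\log C$. So the mutual information between $x^-$ and $x^+$, which equals $\lim(2H_n-H_{2n})$, is finite. Hence $\mu_*$ is absolutely continuous with respect to the product of the laws of $x^-$ and $x^+$.

Let $\beta(n)\in[0,1]$ be the total variation distance between the joint law of $(x_{(-\infty,0]},x_{[n,\infty)})$ and the product of its marginals. We have shown that $\beta(n)\le\beta(1)<1$. Berbee's theorem (\cite{Be}, see also \cite[\S4]{Br}) states that, for an ergodic stationary sequence, $\lim\beta(n)=1-1/k$ for some $k\in\{1,2,\dots,\infty\}$, and that for finite $k$ the two-sided tail $\sigma$-algebra consists of $k$ atoms. Here $k$ is finite. The shift permutes the atoms, so total ergodicity forces $k=1$. Thus $\beta(n)\to0$, that is, the partition into cells is weak Bernoulli. It generates, so $\mu_*$ is Bernoulli by \cite{FO}.
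\end{proof}

\subsection{Periodic Orbits (Theorem~\ref{thm:periodic})}

\begin{lemma}\label{lem:point}
Let $Z\subset M'$ be a nonempty compact set with $T^nZ=Z$. If all points of $Z$ have the same itinerary, and it contains a strict letter, then $Z$ is a single point.
\end{lemma}

\begin{proof}
We may assume that $Z$ lies in a strict cell. By Lemma~\ref{lem:cell}, the union $N$ of the boxes spanned by u-related pairs in $Z$ is a compact subset of this cell. If $z,z'\in Z$ are u-related, every $T^{kn}$ with $k\ge0$ maps the segment between them to an increasing curve in $N$. These curves have bounded length, so $z=z'$ by Lemma~\ref{lem:contract}b). The mirror argument applies to s-related pairs.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:periodic}]
By Lemma~\ref{lem:point}, distinct points of $\Fix_n$ lie in distinct cylinders of length $n$. So the upper bound follows from Proposition~\ref{prop:growth}.

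Let $\Gamma$ be occupied by $\mu_*$. By Lemmas~\ref{lem:many} and~\ref{lem:concat}, it has at least $c^{J!}e^{nh}$ loops of length $n$ for every large multiple $n$ of $J!$. By Theorem~\ref{thm:class}, it has a loop of every large length. Concatenating, we obtain at least $c'e^{nh}$ loops of length $n$ for every large $n$.

Each loop $w$ contains a strict letter and defines a periodic sequence $w^\infty\in X$. Discard $w$ if one of its cyclic permutations, cut in the middle, is an exposed pair. By Lemma~\ref{lem:k33} and Proposition~\ref{prop:growth}, this remov only $O(ne^{5nh/6})$ loops. For the others, the set of points with itinerary $w^\infty$ is nonempty and compact, as in the proof of Proposition~\ref{prop:typical}. By Lemma~\ref{lem:point}, it is a point of $\Fix_n$. This gives the lower bound.

Finally, the itineraries of the points of $\Fix_n$ have distinct initial words of length $n$, and $\frac1n\log\#\Fix_n\to h$. By \cite[proof of Theorem~8.6]{Wa}, every limit on $X$ of the uniform measures on these itineraries has entropy $h$. So they converge to $\mu_*$ on $X$. By Proposition~\ref{prop:typical}a), long cylinders of small diameter cover all but a set of small $\mu_*$-measure. Hence the convergence also holds on $M$.
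\end{proof}

\end{document}
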